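# Life Below Capacity: From the Area Theorem to Block Decoding of BCH Codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider BCH codes on binary memoryless symmetric (BMS) channels under maximum likelihood decoding. Do they achieve capacity in Shannon's sense, with the whole codeword recovered? We prove that they do. At any fixed rate below capacity, a binary primitive narrow-sense BCH code of length $n$ has block error probability at most $\exp(-cn/\log n)$. The proof uses only linearity, double transitivity and minimum distance. It also shows that every doubly transitive binary linear code has polynomially small bit error probability below capacity.

## I. Introduction

The area theorem of Méasson, Montanari, Richardson and Urbanke [1] says that the GEXIT curve of a code integrates to its rate. If the curve is a step function, the step must therefore be at capacity.

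On the erasure channel, Kudekar et al. [2] turned this observation into a coding theorem. Doubly transitive codes have bit erasure probability $n^{-c}$ below capacity. Those with minimum distance $n^{1-o(1)}$, including extended BCH codes, have vanishing block erasure probability.

For other BMS channels, Reeves and Pfister [3] proved that Reed–Muller codes have vanishing bit error probability up to capacity. Abbe and Sandon [4] obtained vanishing block error probability. These proofs and their extensions [5] need a nesting property that is not known for BCH codes. The transfer from erasures to errors in [6] needs no nesting, but stops short of capacity.

Call a codeword a *competitor* if it is at least as likely as the transmitted one. There are two questions.

(A) Can a competitor lie at linear distance from the transmitted word?

(B) Can one lie at distance $o(n)$?

The limiting GEXIT curve is relevant only to (A). BCH codes of fixed rate have minimum distance of order $n/\log n$, so block decoding also requires (B).

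We show that, below capacity, a doubly transitive code has with high probability no competitor beyond distance $n^{1-c}$ on the binary symmetric channel (BSC). On every BMS channel, the optimal bit and block error probabilities then satisfy
$$P_b\le n^{-c},\qquad\qquad P_B\le e^{-cd}\quad\text{if the minimum distance is } d\ge n^{1-c}.$$
The precise statements are Theorem 2 and Corollary 2. They do not give an efficient decoder or an explicit blocklength, and they leave block decoding open for doubly transitive codes of smaller distance.

In Sec. II the area theorem gives $H(X|Y)=o(n)$, assuming that the extrinsic estimate of a bit concentrates. In Sec. III we use a fictitious decoder to combine light competitors into one of linear weight, which answers both questions. Sec. IV proves the concentration, and Sec. V treats general channels.

Codes are binary and linear, with coordinates $0,\dots,n-1$. We write $G$ for the permutation group of the code, assumed doubly transitive, and $G_0$ for the stabilizer of $0$. The codeword $X$ is uniform and $Y$ is the output. Entropies, including the binary entropy $h(p)$, are in nats. Rates and capacities are in bits. We freely use the Gaussian Poincaré, log-Sobolev and hypercontractive inequalities, and the equivalence of $L^q$ norms for polynomials of bounded degree on a biased cube.

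## II. Area Theorem for the Binary Symmetric Channel

Write the code multiplicatively, $\mathcal C\subset\{\pm1\}^n$. On the BSC($p$) we have $Y=Xz$, where the $z_j$ are independent with mean $\theta=1-2p\in(0,1)$ and joint law $\mu$. Put
$$f(y)=\mathbb E[X_0\mid Y_{\sim0}=y_{\sim0}],\qquad m=\operatorname{artanh}(\theta f),$$
and evaluate both functions at $z$. Since $f(cz)=c_0f(z)$ for $c\in\mathcal C$, we have $\mathbb Ef=\mathbb Ef^2$. This common value $q(\theta)$ is nondecreasing, by data processing. Summing over a coset gives
$$\log\mu(z\mathcal C)=z_0m+(\text{a function of }z_{\sim0}).\tag{1}$$
Differentiating $H(X|Y)=nh(p)+\mathbb E\log\mu(z\mathcal C)$ and using transitivity, we get
$$\mathsf{GEXIT}\equiv\frac1n\frac{d}{dp}H(X|Y)=h'(p)-2\,\mathbb Em .$$

Fix a sequence of codes with $n\to\infty$. Here and in Sec. IV, limits are taken along a free ultrafilter.

**Proposition 1.** *For almost every $\theta$ there are $\theta_n\to\theta$ with $\operatorname{Var}_{\theta_n}(f)\to0$.*

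We use this as in [3]. Since $\operatorname{Var}f=q(1-q)$, the limit of $q$ is a step function, with its step at some $p_*$. Thus $\mathsf{GEXIT}$ tends to $0$ for $p<p_*$ and to $h'(p)$ for $p>p_*$. The convergence is locally uniform by monotonicity of $q$, and it is dominated by $2h'$. Integrating over $(0,1/2)$ shows that the capacity at $p_*$ equals the limiting rate. The sequence was arbitrary, so we obtain

**Corollary 1.** *If the BSC($p$) has capacity greater than $R$, then $H(X|Y)=o(n)$, uniformly over doubly transitive codes of rate at most $R$.*

## III. Fractional Decoder

In this section codewords and error patterns are subsets of coordinates. A codeword $c$ is a competitor for the error pattern $E$ when $|c\cap E|\ge|c|/2$.

Fix $0<p<p'<1/2$ and a weight $w>0$ that occurs in the code. Let $\xi$ be a standard Gaussian vector and $\zeta_j=\psi(\xi_j)$. Here $\psi:\mathbb R\to[0,1]$ is nondecreasing and Lipschitz, with $\mathbb P(\zeta_j=1)=p$ and $\mathbb P(\zeta_j>0)=p'$. Constants $C$ depend only on $p,p'$.

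The fractional decoder selects a mixture of codewords of weight $w$, with a cap $B\ge1$ on the credit received from each coordinate. Let $K_B$ consist of the $x\in[0,B]^n$ such that
$$x\le\frac nw\sum_{|c|=w}\lambda_c1_c$$
for some probability vector $\lambda$. Put
$$\Phi(B)=\frac1n\,\mathbb E\max_{x\in K_B}\langle\zeta,x\rangle .$$
The set $K_B$ is convex and $G$-invariant, and it contains the all-one vector. The cap $B=n/w$ imposes no restriction. A bounded cap forces the credited part of the mixture to spread over linearly many coordinates.

**Lemma 1.** *If $C\le B\le n^{1/40}$ and $L=\log B$, then*
$$\Phi(B)-\Phi(\sqrt B)\le C\Big(L^{-1/4}+\sqrt{L/\log n}\Big).$$

This is a multiple-peaks statement in the spirit of [7, 8]. What matters here is that the losses are summable along $B,\sqrt B,\dots$. We use a martingale analysis of influences, as in [9], and hypercontractivity, as in [10]. The idea is that a large coordinate of the optimizer is influenced mainly by other large coordinates. It cannot become predictable until they do, and this gives a Gronwall inequality.

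*Proof.* Set
$$\eta=20L/\log n,\qquad \beta=L^{-1/4}+\sqrt\eta,\qquad\gamma=\beta/L,\qquad\Delta=\sqrt L .$$

*Regularization.* For $\zeta\in\mathbb R^n$, let $x(\zeta)$ maximize $\langle\zeta,x\rangle-\gamma\sum x_i\log x_i$ over $K_B$. Its coordinates are positive, and it is the gradient of a convex function. The optimality conditions at two points give
$$\gamma\langle x-x',\log x-\log x'\rangle\le\langle\zeta-\zeta',x-x'\rangle .$$
Hence $x$ is Lipschitz, and almost everywhere its Jacobian $J$ is symmetric with $0\preceq J\preceq\operatorname{diag}(x)/\gamma$. Convolve $x$ with a narrow isotropic Gaussian, so that this holds everywhere. The result is $G$-equivariant and takes values in $K_B$, and
$$\mathbb Ex_i\le1,\qquad \mathbb E\langle\zeta,x\rangle/n\ge\Phi(B)-2\beta.\tag2$$

Write $\partial_j=\partial/\partial\xi_j$ and $I_{ij}=(\partial_jx_i)^2/x_i$. The matrix $\tilde J_{ij}=J_{ij}/\sqrt{x_ix_j}$ satisfies $\tilde J^2\preceq\tilde J/\gamma\preceq\gamma^{-2}$. Therefore
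$$\sum_jI_{ij}/x_j\le C\gamma^{-2},\qquad\sum_iI_{ij}\le C\gamma^{-1}\partial_jx_j.\tag3$$
Let $\mathbb E_j$ integrate over $\xi_j$, and let a hat denote evaluation at $\zeta_j=1$. Then $x_j\le\hat x_j$, and $\hat u\le\mathbb E_ju/p$ for every function $u(\zeta)\ge0$. Integrating (3) gives, for $T\ge0$,
$$\mathbb E_j\Big[1_{x_j>T}\sum_iI_{ij}\Big]\le C\gamma^{-1}(\hat x_j-T)_+.\tag4$$

*Martingales.* Let $\xi(s)$ be a Brownian motion with $\xi(1)=\xi$, and let $\mathbb E_{is}$ denote expectation given $(\xi(s),\xi_i)$. For $L/8\le l\le L/4$ put
$$y_i^l=1+(\sqrt{x_i}-e^{l/2})_+^2,\qquad M_i^l(s)=\mathbb E_{is}y_i^l,\qquad \mathcal E_l(s)=\mathbb E\Big[M_i^l(s)\log\frac{M_i^l(s)}{M_i^l(0)}\Big].$$
The last quantity does not depend on $i$ and is at most $3L$. We have
$$x_i\le2y_i^l+2e^l,\qquad(\partial_jy_i^l)^2/y_i^l\le I_{ij}1_{x_i>e^l},\qquad M_i^l(0)\le1+1/p .$$
Since $u\log(u/v)-u+v\ge0$, the bound on $M_i^l(0)$ implies
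$$\mathbb E(M_i^l(s)-T)_+\le C\mathcal E_l(s)/L\qquad(T\ge B^{1/16}).\tag5$$
Dropping the superscript, Itô's formula gives
$$\mathcal E_l'(s)=\frac12\sum_{j\ne i}\mathbb E\frac{(\mathbb E_{is}\partial_jy_i)^2}{M_i}.$$
By Cauchy–Schwarz, averaging over $i$, and (4) with $T=0$, this is always at most $C/\gamma$.

We improve this bound for $s\le1-\eta$ and $l-2\Delta\ge L/8$. Put $T=e^{l-\Delta}$ and split $\partial_jy_i$ according to whether $x_j>T$. By Cauchy–Schwarz and (3), the part with $x_j\le T$ contributes at most
$$C\gamma^{-2}T\,\mathbb P(x_i>e^l)\le C\gamma^{-2}e^{-\Delta}.$$

*Decorrelation.* For the other part, put $a_j=\min(1,x_j/T)$ and
$$Z_{ij}=\mathbb E_{is}[1_{x_j>T}\,\partial_jy_i],\qquad R_{ij}=\mathbb E_{is}[y_ia_j]-M_i\,\mathbb E[a_j|\xi(s)].$$
The vectors $y$ and $a$ are $B^2$-Lipschitz in $\xi$. Write $R_{ij}$ as the conditional covariance of $y_i$ and $a_j$, plus $M_i(\mathbb E_{is}a_j-\mathbb E[a_j|\xi(s)])$. The Poincaré inequality bounds the conditional covariance matrix of $a$ by $B^4$. Applied in coordinate $i$ alone, it bounds the second term. Together these give $\sum_j\mathbb ER_{ij}^2\le4B^6$.

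Double transitivity now yields, for $j\ne i$,
$$\mathbb P(R_{ij}>1/B)\le\frac{4B^8}{n-1}\le n^{-1/2},\qquad\mathbb E[(\partial_jy_i)^2\mid\xi_i]\le\frac{B^4}{n-1}.$$
Hypercontractivity, conditionally on $\xi_i$, gives $\|Z_{ij}\|_{1+1/s}^2\le B^4/(n-1)$. Since $M_i\ge1$, Hölder's inequality bounds the total contribution of the events $R_{ij}>1/B$ by $B^4n^{-\eta/4}=1/B$. Outside these events, Cauchy–Schwarz gives
$$Z_{ij}^2/M_i\le\mathbb E_{is}[I_{ij}1_{x_j>T}]\,\big(\mathbb E[\hat a_j|\xi(s)]+1/B\big).$$

*Closing the inequality.* The last factor depends neither on $i$ nor on the $j$th Brownian coordinate. We may therefore average over $i$ and apply (4). With $\bar M=\mathbb E[y_j^{l-2\Delta}\mid\xi(s)_{\sim j}]$, we have
$$\mathbb E[(\hat x_j-T)_+|\xi(s)]\le C\bar M,\qquad\mathbb E[\hat a_j|\xi(s)]\le\min(1,C\bar M/T)+2e^{-\Delta}.$$
The remaining contribution is thus at most
$$C\gamma^{-1}\big(e^{-\Delta}+\mathbb E[\bar M1_{\bar M>2\sqrt T}]\big).$$
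By Jensen's inequality and (5), the last expectation is at most $2\mathbb E(\bar M-\sqrt T)_+\le C\mathcal E_{l-2\Delta}(s)/L$. Hence
$$\mathcal E_l'(s)\le\frac C\beta\,\mathcal E_{l-2\Delta}(s)+C\gamma^{-2}e^{-\Delta},\qquad\mathcal E_l(0)=0 .$$
Iterate this $k=\lfloor\sqrt L/16\rfloor$ times. Since $1/\beta\le L^{1/4}$, for large $L$ we get
$$\mathcal E_{L/4}(1-\eta)\le3L\frac{(C/\beta)^k}{k!}+Ce^{C/\beta}\gamma^{-2}e^{-\sqrt L}\le1 .$$
Thus $\mathcal E_{L/4}(1)\le1+C\eta/\gamma$. By (5),
$$\mathbb E(x_i-\sqrt B)_+\le2\,\mathbb E(y_i^{L/4}-B^{1/4})_+\le C(1/L+\eta/\beta)\le C\beta .$$
The vector $\min(x,\sqrt B)$ lies in $K_{\sqrt B}$, so (2) completes the proof. ∎

Fix a small $\delta>0$, and sum Lemma 1 along repeated square roots of $n/w$. Both error terms form geometric series. Hence there are $c_1>0$ and $B_1$, depending only on $p,p',\delta$, such that
$$\Phi(n/w)\le\Phi(B_1)+\delta\qquad\text{for all }w\ge n^{1-c_1}.\tag6$$

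We now use linearity. Given $\zeta$, take an optimal $x\in K_{B_1}$ and its mixture $\lambda$. Put $a=\delta/B_1$. Add up a Poisson number, with mean $an/w$, of independent codewords drawn from $\lambda$. The sum $c$ has expected weight at most $an$. It contains $j$ with probability at least
$$(1-e^{-2ax_j})/2\ge(1-\delta)ax_j .$$
For the BSC($p'$) error pattern $E'=\{j:\zeta_j>0\}$, it follows that
$$\mathbb E\big[2|c\cap E'|-|c|\big]\ge an\big(2(1-\delta)\Phi(B_1)-1\big).$$
The posterior probability of the transmitted word is at most $(p'/(1-p'))^{2|c\cap E'|-|c|}$. So the left side is at most $C\,H(X|Y)$ on the BSC($p'$).

Suppose this channel has capacity greater than $R$. Corollary 1 and (6) then give, for large $n$ and all $w\ge n^{1-c_1}$,
$$S_w(p)\equiv\frac1w\,\mathbb E_p\max_{|c|=w}|c\cap E|\le\Phi(n/w)\le\frac12+3\delta .$$

For $p_0<p$, adding independent errors shows that
$$1-S_w(p)\le\frac{1-p}{1-p_0}\,(1-S_w(p_0)).$$
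If $\delta$ was chosen small enough, then $S_w(p_0)\le1/2-\delta$.

Finally, removing one error lowers $\max_c|c\cap E|$ by at most one, and this can happen for at most $w$ coordinates. The one-sided bounded differences inequality [11, Thm. 6.7] therefore bounds the probability of exceeding the mean by $\delta w$ by $e^{-\delta^2w/2}$. This establishes

**Theorem 1.** *Let the BSC($p_0$), $0<p_0<1/2$, have capacity greater than $R$. There is $c>0$ such that, for every sufficiently long doubly transitive code of rate at most $R$ and every $w\ge n^{1-c}$, a competitor at distance $w$ exists with probability at most $e^{-cw}$.*

## IV. Concentration of the Extrinsic Estimate

We return to the notation of Sec. II and prove Proposition 1. We show that $m$ becomes a function of countably many Gaussian variables, and then that this function is even. The symmetry of the second derivatives of (1) finally forces it to be constant.

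### Periodic functions

Put $\sigma=\sqrt{1-\theta^2}$ and $\varphi_j=(z_j-\theta)/\sigma$, and call $t=\log(\theta/\sigma)$ the *level*. Identify a function with its coefficients in the orthonormal basis $\varphi_S=\prod_{j\in S}\varphi_j$, so that $L^2$ does not depend on $t$. Let $\partial_j=\partial/\partial\varphi_j$ and $N\varphi_S=|S|\varphi_S$. The flip $\tau_j$ of $z_j$ satisfies $\tau_j-1=-2z_j\partial_j/\sigma$.

A *field* is a vector of functions $W=(W_j)_{j\neq0}$, for instance $\nabla h=(\partial_jh)_{j\ne0}$. We write $zW=(z_jW_j)$, $\tau W=(\tau_jW_j)$, and so on.

Call a function or field *periodic* if it is constant on cosets of $\mathcal C$. Let $\Pi=\Pi_t$ be the orthogonal projection onto the periodic ones. With $r_j=\tau_j\mu/\mu=\varphi_j^2=1-2e^t\varphi_j$ and $\rho_j=\Pi r_j$, Bayes' rule and (1) give
$$\tau_j\Pi h=\rho_j^{-1}\Pi(r_j\tau_jh),\qquad\rho_0=e^{-2z_0m}.\tag7$$
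Averaging over additional noise acts as $e^{-(t-s)N}$. It maps the periodic functions of level $s<t$ onto those of level $t$. Hence, for any coefficient vector $v$,
$$\frac d{dt}\|y\|^2=-2\langle y,Ny\rangle,\qquad y=(1-\Pi_t)e^{-tN}v.\tag8$$

### The Gaussian limit

From now on our objects are norm-bounded sequences, identified when their difference tends to zero. They form Hilbert spaces. An element is periodic if it has a periodic representative. Polynomials have bounded degree.

A homogeneous polynomial of degree $k$ is a symmetric tensor with $k$ legs that vanishes on diagonals. A field has one further leg, its *marker*. Call an element *compact* if its orbit under sequences from $G_0$ is totally bounded. Tensor products and bounded $G_0$-equivariant linear maps preserve compactness.

Let $\nu$ be the uniform measure of mass $n$ on $G$. For a tensor $y$ and a nonempty set $B$ of its legs, let $y_B$ send a tensor $s$ on $B$ to the function $g\mapsto gy\frown s$ in $L^2(\nu)$. Here $\frown$ is contraction along $B$. Call $y$ *$B$-bounded* if it has a representative with $\|y_B\|_{op}$ bounded, and *$B$-regular* if it is a limit of $B$-bounded tensors. When $B$ consists of all legs, we say *fully* bounded or regular. The unit vector $\mathbf e$ at coordinate $0$ is fully bounded.

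By Cauchy–Schwarz, if $y$ is $B$-bounded, then $y\otimes y'$ is $B'$-bounded whenever $B'$ meets the legs of $y$ in $B$. Contracting legs outside $B$ against any tensor also preserves $B$-boundedness.

**Lemma 2.** *If $y,y'$ are compact and $y$ is $B$-regular, then $\max_{g\notin G_0}\|gy\frown y'\|\to0$, where the legs $B$ are contracted with any $|B|$ legs of $y'$.*

*Proof.* Suppose the norm exceeds $\epsilon$ at some $g\notin G_0$. By compactness, a positive fraction of $G_0$ moves $y$ and $y'$ by less than any prescribed amount. Since $G\setminus G_0=G_0gG_0$, the norm exceeds $\epsilon/2$ on a set of measure $\Omega(n)$. But for a close $B$-bounded approximant of $y$, the squared norm has bounded integral. ∎

Let $\mathcal P$ denote the compact polynomials, scalar or field, that do not involve $z_0$. Taking $y=\mathbf e$ shows that $\max_j\|\partial_jh\|\to0$ for $h\in\mathcal P$.

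Let $\diamond$ be the product in which $\varphi_j^2$ is replaced by $0$. For a scalar $R=\sum R_S\varphi_S$, the adjoint of $R\,\diamond$ is $R(\partial)=\sum R_S\partial_S$. We have the exact formulas
$$h\otimes h'=\sum_S\varphi_S^2\;\partial_Sh\diamond\partial_Sh',\tag9$$
$$\partial_S(h\otimes h')=\sum_{S_1\cup S_2=S}\ \prod_{j\in S_1\cap S_2}\Big(\frac{-2z_j}\sigma\Big)\;\partial_{S_1}h\otimes\partial_{S_2}h'.\tag{10}$$
If $h\in\mathcal P$, the factor $\varphi_S^2$ in (9) may be dropped with error $o(1)$. Indeed, expanding it leaves an error $\sum_{E\ne\emptyset}\varphi_EY_E$, where $Y_E$ is free of $z_E$ and $\|Y_E\|\le C\|\partial_Eh\|\|\partial_Eh'\|$.

A homogeneous scalar $Q\in\mathcal P$ of positive degree is *primitive* if $R(\partial)Q=0$ for all homogeneous $R$ with $0<\deg R<\deg Q$. A homogeneous field $\eta\in\mathcal P$ is *diffuse* if $R(\partial)\eta=0$ for all homogeneous $R$ of positive degree. Equivalently, the corresponding matrices formed from these tensors have operator norm $o(1)$. The decomposition below is a limiting form of those in [12, 13, 14].

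For primitive $Q$, formulas (9) and (10) give
$$Qh=Q\diamond h+Q(\partial)h+o(1),\qquad Q(\partial)(hh')=h'Q(\partial)h+hQ(\partial)h'+o(1),\tag{11}$$
uniformly over unit polynomials of given degree. The omitted terms are controlled by these operator norms or by $\max_j\|\partial_jQ\|$.

Since $\mathbb E[Qh]=\mathbb E\,Q(\partial)h$, the moments of primitives obey the Gaussian recursion. Thus primitives are jointly Gaussian in the limit, $Q(\partial)$ is a directional derivative, and $\diamond$-products of orthonormal primitives are Hermite polynomials. By polynomial approximation, this identification respects composition with Lipschitz functions. For diffuse $\eta$, formula (9) similarly gives
$$\textstyle\sum_j\eta_jW_j=\sum_j\eta_j(\partial)W_j+o(1).\tag{12}$$
In particular, the pointwise inner product of two diffuse fields is constant.

Hermite polynomials in primitives, and their products with diffuse fields, span a dense subspace of $\mathcal P$. To see this, let $h\in\mathcal P$ be homogeneous. The map $R\mapsto R(\partial)h$ is Hilbert–Schmidt and depends continuously on $h$. As $h$ runs over its totally bounded orbit, the images of the unit ball therefore have totally bounded union. So the range of this map consists of compact elements, and the same holds for its adjoint. If $h$ is orthogonal to all $\diamond$-products of lower-degree elements of $\mathcal P$, it follows that $h$ is constant, primitive or diffuse. Induction on the degree proves the claim.

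Two kinds of operators preserve the closed span of the diffuse fields.

* An operator acting on each $W_j$ through coordinate $j$ alone, in the same way for all $j$, does so. It commutes with every primitive $Q(\partial)$ up to $O(\max_j\|\partial_jQ\|)$. Examples are $z$ and $\tau$.
* Call a tensor with a marker *regular* if it is $B$-regular for all $B$ containing the marker. Let $P$ be the orthogonal projection onto regular tensors. Regularity is preserved by $G_0$, by permuting, adjoining or contracting ordinary legs, and by projecting the marker onto $\mathbf e$. It is also preserved by restriction to a diagonal, which is an average of sign changes on two legs. This list is closed under adjoints, so $P$ commutes with each operation. Hence $P$ preserves diffuse fields.

Closing under countably many operations, we find separable closed graded spaces $\mathbb G$, spanned by primitives, and $\mathbb D$, spanned by diffuse fields, as follows. Let $x$ be the Gaussian process indexed by $\mathbb G$, and put $\mathbb F=L^2(z_0,x)$ and $\mathbb V=\mathbb F\otimes\mathbb D$. Then $\mathbb D$ contains the gradients of primitives in $\mathbb G$ and is preserved by the operators above. For rational $s$ and $v$ in $\mathbb F$ or $\mathbb V$, the homogeneous parts of $\Pi_sv$ lie in the same space.

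Let $\mathbb H\subset\mathbb G$ be the closed span of the primitives with regular gradient. By symmetry of their tensors, these primitives are $B$-regular for every $B$. Choose a homogeneous orthonormal basis $Q^\alpha$ adapted to $\mathbb H\oplus\mathbb H^\perp$, with degrees $k_\alpha$. Write $x_\alpha$ for the corresponding Gaussians and $D_\alpha=\partial/\partial x_\alpha$. By (10),
$$\nabla h=\sum_\alpha D_\alpha h\;\nabla Q^\alpha,\qquad\langle\nabla Q^\alpha,\nabla Q^\beta\rangle=k_\alpha\delta_{\alpha\beta}.\tag{13}$$
Below, $\chi$ denotes a normalized Hermite polynomial in the $x_\alpha$.

### Translation invariance

Take the basis $\{\chi,\varphi_0\chi\}$ of $\mathbb F$ and a homogeneous basis of $\mathbb V$. For each basis element $v$, let $a_v(t)$ be the limit of $\|y\|^2$ in (8). Call $t$ *good* if all these monotone functions are differentiable there. Almost every level is good.

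**Lemma 3.** *Let $t$ be good, let $t_n\to t$, and put $\Pi=\Pi_{t_n}$.*

*(a) $\Pi$ preserves $\mathbb F$ and $\mathbb V$. For a basis element $v$, the vectors $v_s=e^{-(t_n-s)N}\Pi_se^{(t_n-s)N}v$ tend to $\Pi v$ as $s\uparrow t$, and $\langle v_s,Nv_s\rangle$ stays bounded.*

*(b) On $\mathbb F$, $\Pi$ is conditional expectation given a $\sigma$-algebra $\mathcal A$. This $\sigma$-algebra is invariant under the group $\mathcal T$ generated by $\tau_0$ and the translations $x\mapsto x+b$, $b\in\mathbb G$.*

*(c) On $\mathbb V$, $\Pi$ is the tensor product of $\mathbb E[\cdot|\mathcal A]$ with an orthogonal projection of $\mathbb D$.*

*Proof.* (a) Let $v$ have degree $k$. Put $\delta=t-s$ and $y=(1-\Pi_s)e^{\delta k}v$. Since $v_s$ is periodic and $v-v_s=e^{-\delta N}y$,
$$\|v_s-\Pi v\|^2+\langle y,(1-e^{-2\delta N})y\rangle=e^{2tk}(a_v(s)-a_v(t))=O(\delta).$$
This gives convergence, and $2\delta Ne^{-2\delta N}\le1-e^{-2\delta N}$ gives the bound. Taking $s$ rational shows that $\Pi v$ lies in $\mathbb F$ or $\mathbb V$.

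(b) The periodic elements of $\mathbb F$ form a closed subspace that contains the constants and is closed under absolute values. Hence they equal $L^2(\mathcal A)$ for some $\mathcal A$. They are clearly preserved by $\tau_0$.

Call a periodic element *smooth* if it has a periodic representative with $\|e^{\delta N}h\|$ bounded for some $\delta>0$. Such elements are dense by (a). For primitive $Q$, the operator
$$\sum_SQ_S\prod_{j\in S}(z_j\partial_j/\theta)=Q(\partial)+\sum_{E\ne\emptyset}e^{-t|E|}\varphi_E\,(\partial_EQ)(\partial)\,\partial_E$$
is a polynomial in flips, so it preserves periodicity exactly. The last sum has norm at most $\max_j\|\partial_jQ\|$ times a polynomial in the degree. Thus all Gaussian derivatives of a smooth periodic $h$ are smooth and periodic. Its Taylor series converges in $L^2$, so $h(z_0,x+Q)$ is periodic. Density gives (b).

(c) Apply the same replacement of $\partial_j$ by $z_j\partial_j/\theta$ in (12). It shows that periodic fields are $\mathcal A$-measurable functions with values in $\mathbb D$. They form a closed $L^\infty(\mathcal A)$-module, so they are the sections of a measurable family of subspaces of $\mathbb D$. The argument of (b) makes this family $\mathcal T$-invariant. By the zero-one law it is constant. ∎

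### The posterior covariance

Let $\ell_t(v)\in\mathbb G$ be the projection of $\Pi v$ onto the linear functions of $x$. Fix a countable dense set of good levels $s$.

For such an $s$ and a scalar basis element $v$, the field $z\nabla\Pi_sv$ is periodic by Lemma 3(a). By Lemma 3(c), so is its mean $z\nabla\ell_s(v)$. Choose a periodic representative and apply $(1-\tau)/2$ to it. The result has the form $zw^s$, with $\partial_jw^s_j=0$.

At any level $t>s$, put $w=e^{-(t-s)(N+1)}w^s$. Then $zw$ is exactly periodic, and $w$ represents $\nabla Q$ for $Q=e^{-(t-s)N}\ell_s(v)$. Moreover
$$h=\textstyle\sum_j\varphi_jw_j=e^{-(t-s)N}\sum_j\varphi_jw_j^s$$
represents $NQ$.

Now fix a good $t$ at which all the monotone functions $\lim\|(1-\Pi_t)h\|^2$, for $s<t$, are also differentiable. Almost every $t$ qualifies. We can choose $t_n\to t$ so that
$$\langle\Pi h,N\Pi h\rangle=O(1)\quad\text{for each of these }h\text{ and for }h=\varphi_0.\tag{14}$$
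Indeed, enumerate the functions, and let $K_i$ be one plus the absolute limiting slope of the $i$th. Sum the first $M$ absolute derivatives with weights $2^{-i}/K_i$. On a short interval at $t$, this sum has average at most one. Pick a point where it is at most one, let $M\to\infty$ slowly, and use (8).

We work at the levels $t_n$ from now on, and write $\ell=\ell_t$. Let $\mathcal K$ be the span of the vectors $Q$ just constructed. By Lemma 3(a), each $\ell(v)$ lies in the closure of $\mathcal K$ for the norm $\langle\cdot,N\cdot\rangle^{1/2}$. By (7) and (14), $m\in\mathbb F$ and $\mathbb E|Dm|^2\le\langle m,Nm\rangle<\infty$.

Let $\Gamma$ be the covariance matrix of $(r_j)$ given the coset, and put
$$A=-\tfrac{\sigma^2}4\operatorname{diag}(z/\rho)\,\Gamma\operatorname{diag}(z).$$
By (7), the conditional covariance of $r_j$ and $h$ is $\rho_j\big((\tau_j-1)\Pi h+\tau_j\Pi(\tau_j-1)h\big)$. Also $(1+r_j)z_j=2\varphi_j/\sigma$. In the coordinates $j\ne0$ we therefore have
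$$Aw=\nabla\Pi h+z\tau\Pi(z\nabla h),\qquad A\operatorname{diag}(z)\,\mathbf e=\tfrac\sigma2\nabla\rho_0.\tag{15}$$
The term $z\tau\Pi(z\nabla h)$ lies in $\mathbb D$, by Lemma 3(c). By (14), $\Gamma\omega$ is bounded in $L^2$ for $\omega=zw$ and for $\omega=\mathbf e$. Transitivity then gives $\mathbb E\|\Gamma\|_F^2=O(n)$.

Define $\Gamma_\Lambda$ by deleting the eigenvalues of $\Gamma$ above $\Lambda$, and define $A_\Lambda$ accordingly. Then $\mathbb E\|A_\Lambda\|_F^2\le Kn$, with $K$ independent of $\Lambda$.

Tested against any $W\in\mathbb V$, both identities (15) hold for $A_\Lambda$ in the limit $\Lambda\to\infty$. To check this, note that the error is a multiple of $\mathbb E\langle\omega',(\Gamma-\Gamma_\Lambda)\omega\rangle$, where
$$\omega'=\rho^{-1}\Pi(zW)=\tau\Pi\tau(zW/r)\in\mathbb V .$$
Since $\Gamma\omega$ is bounded, we may approximate $\omega'$ by a smooth periodic field. For such a field,
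$$\mathbb E\langle\omega',\Gamma\omega'\rangle\le\Big\|\sum_j(r_j-\tau_j)\omega_j'\Big\|^2=\frac4{\sigma^2}\|\nabla^*(z\tau\omega')\|^2=O(1).$$
Cauchy–Schwarz for the form $\Gamma-\Gamma_\Lambda$ now bounds the error by $O(\Lambda^{-1/2})$.

### A counting inequality

The $n$ coordinates must share the squared Frobenius norm $Kn$. The next lemma makes this precise.

**Lemma 4.** *Let $A(z)$ be any $G$-equivariant matrix function with uniformly bounded operator norm and $\mathbb E\|A\|_F^2\le Kn$. For $\eta,\omega\in\mathbb D$ put $A[\chi,\eta,\omega]=\lim\mathbb E[\chi\langle\eta,A\omega\rangle]$.*

*(a) If $\chi$ involves a variable of $\mathbb H$, then $A[\chi,\eta,\omega]=A[\chi,P\eta,P\omega]$.*

*(b) Let $\chi_a$ be finitely many nonconstant Hermite polynomials in the variables of $\mathbb H$. Let $Q_a\in\mathbb H$ all have degree $k$, and let $\omega_a\in\mathbb D$. Then*
$$\Big|\sum_aA[\chi_a,\nabla Q_a,\omega_a]\Big|^2\le K\Big\|\sum_a\chi_a\otimes\nabla Q_a\otimes\omega_a\Big\|^2 .$$

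*Proof.* By continuity and linearity, assume that all fields are homogeneous. For any matrix polynomial $T$, averaging over $G$ gives
$$|\mathbb E\langle A,T\rangle|^2\le\frac Kn\Big\|\int gT\,d\nu\Big\|^2=K\int\langle T,gT\rangle\,d\nu.\tag{16}$$
If $y$ is fully bounded, then $\|\int g(y\otimes y')\,d\nu\|\le C_y\sqrt n\,\|y'\|$.

*Truncation.* Let $y$ be compact and fully regular, and let $F=y_B$ for the full set of legs. Put $\tilde y=1_{[0,M]}(F^*F)y$. This tensor is compact and fully bounded. The complementary projection commutes with $G$ and has rank at most $n\|y\|^2/M$. Comparing Hilbert–Schmidt norms shows that it sends any fixed fully bounded tensor to one of norm $O(M^{-1/2})$. Hence $\tilde y\to y$ as $M\to\infty$.

The projection $1_{[0,M]}(FF^*)$ is a convolution on $G$, so $\tilde y=\int a(g)\,gy\,d\nu$ for its kernel $a$. Applied to any tensor $y'$, this convolution increases neither $\|y'\|$ nor any $\|y'_B\|_{op}$. Thus $\tilde y$ is $B$-regular whenever $y$ is. We replace each $\chi$ by such an approximant $\tilde\chi$.

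*Passing to $\diamond$-products.* From $\partial_j^*=\varphi_j-\varphi_j^2\partial_j$ we get
$$\tilde\chi\diamond(\eta\otimes\omega)=\sum_S(-1)^{|S|}\varphi_S^2\,\partial_S\tilde\chi\;\partial_S(\eta\otimes\omega).$$
Expand the terms $S\neq\emptyset$ by (10). For fixed $|S_1|$, $|S_2|$ and $E=S_1\cap S_2$, their sum is a matrix product $V_1V_2V_3^{\mathsf T}$. The columns of $V_1$ and $V_3$ are $\partial_{S_1}\eta$ and $\partial_{S_2}\omega$, and the entries of $V_2$ are bounded by $C|\partial_S\tilde\chi|$.

Say $S_1\ne\emptyset$. Then
$$\|V_1\|_{op}^2\le\Big\|\sum_{|S|=|S_1|}\partial_S\eta\otimes\partial_S\eta\Big\|_F,$$
which tends to zero in $L^2$ by (9), since $\eta$ is diffuse. Bound $V_2$ and $V_3$ in Frobenius norm and sum over $E$ by Cauchy–Schwarz. These terms have expected nuclear norm $o(1)$, so their pairing with $A$ vanishes. Also $\eta\otimes\omega=\eta\diamond\omega+o(1)$. Since $\tilde\chi$ is fully bounded, (16) gives
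$$A[\tilde\chi,\eta,\omega]=\lim\mathbb E\langle A,\tilde\chi\diamond\eta\diamond\omega\rangle .$$

*Part (a).* Let $\hat A$ be a homogeneous coefficient tensor of $A$. Any splitting of its legs that separates row from column gives a matrix of bounded operator norm. To see this, restrict the ordinary legs of two test tensors to complementary random sets of coordinates. Pair the resulting vector polynomials through $A$, and average over the sets. Because $\hat A$ vanishes on diagonals, the result is a fixed multiple of the required pairing.

Since $\hat A$ is $G$-invariant and $\tilde\chi$ is fully bounded, $\hat A\frown(\tilde\chi\otimes\omega)$ is $B$-bounded for every $B$ containing the row leg. It is therefore orthogonal to $\eta-P\eta$. Transposing $A$ gives the statement for $\omega$.

*Part (b).* By (a), we may assume that the $\omega_a$ are regular. In the $\diamond$-products, replace them by truncations $\tilde\omega_a$. The error is arbitrarily small by (16). Apply (16) to the suitably normalized symmetrization $T$ of $\sum_a\tilde\chi_a\otimes\nabla Q_a\otimes\tilde\omega_a$. Its norm is arbitrarily close to the norm in the statement. As $\nu(G_0)=1$, it remains to show that the integral over $G\setminus G_0$ vanishes.

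This integral is a finite sum of contraction diagrams. Each joins the legs of three tensors $\tilde\chi,\eta,\tilde\omega$ to those of $g\tilde\chi',g\eta',g\tilde\omega'$. The markers join $\eta$ to $\eta'$ and $\tilde\omega$ to $\tilde\omega'$. Both $\eta$ and $\eta'$ have $k$ legs.

The resulting bipartite graph has a perfect matching. It has no isolated vertex, so Hall's condition can fail in only two ways. Either $\tilde\chi,\eta$ are joined only to $\eta'$, or $\tilde\chi,\tilde\omega$ are joined only to $\tilde\omega'$. In the first case $\eta'$ has more legs than $\eta$. In the second, $\tilde\chi',\eta'$ are joined only to $\eta$, which then has more legs than $\eta'$. Both are impossible.

The diagram is bounded by the product of the norms of the three matched contractions. Its integral is continuous in $\tilde\chi$ and $\eta$, because $\tilde\omega$ and $\tilde\omega'$ are fully bounded. We may therefore assume that $\tilde\chi$ and $\eta$ are each bounded for the legs leading to their partners. Two of the three factors are then bounded in $L^2(\nu)$. The third, containing $\tilde\omega$, tends to zero uniformly by Lemma 2. Indeed, either its partner is $B$-regular for every $B$, or the contraction includes the marker of $\tilde\omega$. ∎

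### The potential

First, $m$ depends only on the variables of $\mathbb H$. Apply the proof of Lemma 4(a) to $A_\Lambda\operatorname{diag}(z)$, with $\varphi_0$ and $\mathbf e$ in place of $\tilde\chi$ and $\omega$. The contracted tensor is regular, so it is orthogonal to $\chi\diamond\eta$ whenever $P\eta=0$. By (15), every Hermite coefficient of $\nabla\partial_0\rho_0=-\sigma\nabla\sinh2m$ is regular. The claim follows from (13).

Put $u=\mathbb E[x|\mathcal A]$. For $\tau\in\mathcal T$, let $r_\tau$ be the ratio of the density at $\tau(z_0,x)$ to that at $(z_0,x)$, and let $\rho_\tau=\Pi r_\tau$. For a translation, $r_b=e^{-\langle b,x\rangle-|b|^2/2}$. Since $\mathcal A$ is invariant, Bayes' rule (7) holds for every $\tau\in\mathcal T$. It gives
$$u(z_0,x+b)=-\partial_b\log\rho_b,\qquad\tau_0u-u=2z_0Dm .$$
The second identity follows by composing the flip and a translation in either order. The first shows that $b\mapsto\mathbb Eu(z_0,x+b)$ is a gradient. Consequently
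$$u=Jx+DU_0-(z_0-\theta)Dm,\tag{17}$$
where $J=\mathbb E[u\otimes x]$ satisfies $0\preceq J\preceq1$, and $U_0$ is a formal Hermite series with terms of order at least three. For nonconstant $\chi$,
$$\langle\ell(D_\alpha^*\chi),Q^\beta\rangle=\langle U_0,D_\alpha^*D_\beta^*\chi\rangle .$$
For such $\chi$, homogeneous $\eta\in\mathbb D$ and $Q\in\mathcal K$, formulas (13) and (15) give
$$\lim_{\Lambda\to\infty}A_\Lambda[\chi,\eta,\nabla Q]=\sum_\alpha\langle\eta,\nabla Q^\alpha\rangle\,\langle\ell(D_\alpha^*\chi),NQ\rangle.\tag{18}$$

Suppose $\chi$ involves a variable of $\mathbb H$. By Lemma 4(a), the vector $\sum_\alpha\langle\ell(D_\alpha^*\chi),NQ\rangle Q^\alpha$ lies in $\mathbb H$. For $Q^\alpha\perp\mathbb H$, let $Q\in\mathcal K$ tend to $\ell(D_\alpha^*\chi)$. We find $\ell(D_\alpha^*\chi)=0$. Hence $U_0=U_1+U_2$, where $U_1$ involves only $\mathbb H$ and $U_2$ only $\mathbb H^\perp$.

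Now let $\alpha,\beta$ and the nonconstant $\chi$ refer only to $\mathbb H$. Put $V_{\alpha\beta}=\sum_\chi\langle U_1,D_\alpha^*D_\beta^*\chi\rangle^2$. Apply Lemma 4(b) and (18) to finitely many pairs $(\alpha,\chi)$ with $k_\alpha=k$, letting the corresponding $Q$ tend to $\ell(D_\alpha^*\chi)$. We get
$$\sum_{\alpha:\,k_\alpha=k}\ \sum_\beta k\,k_\beta V_{\alpha\beta}\le K .$$
Since $V$ is symmetric,
$$\sum_{\alpha,\beta} V_{\alpha\beta}\le2\sum_{k_\alpha\le k_\beta}V_{\alpha\beta}\le2K\sum_kk^{-2}<\infty .$$
Thus $U=U_1-(z_0-\theta)m$ is a square-integrable function with $\mathbb E|DU|^2<\infty$.

We next remove $U_2$. Let $\mathcal A_*$ consist of the events in $\mathcal A$ that depend only on $z_0$ and the variables of $\mathbb H$. Let $\mathbb H_*\subset\mathbb H$ be the closed span of the vectors $\mathbb E[ax]$, $a\in L^\infty(\mathcal A_*)$.

If $b\perp\mathbb H_*$, then $\mathbb E[\langle b,x\rangle\,a\circ\tau]=0$ for all $\tau\in\mathcal T$. The means of the translates determine $a$, so $a$ is constant in the direction $b$. Hence $\mathcal A_*$ depends only on $z_0$ and $\mathbb H_*$. So does $U$, because $z_0m$ and the increments of $DU$ under translations are $\mathcal A_*$-measurable, and $U_1$ has no terms of order below three.

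For $b\perp\mathbb H_*$ and $a\in L^\infty(\mathcal A_*)$, formula (17) now gives
$$0=\mathbb E[a\langle b,x\rangle]=\mathbb E[a\langle b,u\rangle]=\langle Jb,\mathbb E[ax]\rangle .$$
Thus $J$ preserves $\mathbb H_*$. Restricting to this space, we have a $\mathcal T$-invariant $\sigma$-algebra with
$$\mathbb E[x|\mathcal A_*]=Jx+DU,\qquad\mathbb E[r_0|\mathcal A_*]=e^{U-\tau_0U}.\tag{19}$$

### Reflection

We show that $U$ is even in $x$, adapting the uniqueness argument for entropic optimal transport [15].

Since $\mathbb E[u\otimes u]=J$, the operator $J-J^2=\mathbb E[DU\otimes DU]$ has finite trace. We may therefore use coordinates on $\mathbb H_*$ in which $J$ is diagonal.

Draw $(z_0,x)$ and $(z_0',x')$ independently given $\mathcal A_*$. Put $y=x'-x$ and $c_0=z_0z_0'$, and let $\pi$ be the law of $(z_0,x,c_0,y)$. Exchanging the two copies shows that the law of $(c_0,y)$ is invariant under $y\mapsto-y$.

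Define a reference law $\pi_0$ with the same marginal on $(c_0,y)$. Given $(c_0,y)$, its remaining coordinates are independent, with weights
$$\mu(z_0)\mu(z_0c_0)\qquad\text{and}\qquad\exp\big(-(2-J_{\alpha\alpha})x_\alpha^2/2-y_\alpha x_\alpha\big).$$

Let $\tau$ be the flip or a finitely supported translation, applied to both copies. By Bayes' rule, its density ratio under $\pi$ is $r_\tau(z_0,x)\,r_\tau(z_0',x')/\rho_\tau$. By (19),
$$-\log\rho_b=\langle b,Jx\rangle+\langle b,Jb\rangle/2+U(z_0,x+b)-U(z_0,x).$$
So the ratio under $\pi$ equals the ratio under $\pi_0$ times $e^{U\circ\tau-U}$.

Differentiate in $b$. Given $(z_0,c_0,y)$, every finite-dimensional marginal of $\pi$ has relative Fisher information with respect to $\pi_0$ of mean at most $\mathbb E|DU|^2$. The log-Sobolev inequality bounds the relative entropies uniformly, so $\pi\ll\pi_0$. The function $e^{-U}d\pi/d\pi_0$ is invariant under all these $\tau$. By the zero-one law it depends only on $(c_0,y)$. It is positive because the marginals agree.

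Let $\tilde\pi$ be the image of $\pi$ under $(x,y)\mapsto(-x,-y)$. This reflection preserves $\pi_0$, so
$$\log\frac{d\pi}{d\tilde\pi}=F_1(z_0,x)+F_2(c_0,y),\qquad F_1=U(z_0,x)-U(z_0,-x).$$
The laws $\pi$ and $\tilde\pi$ have the same marginals on $(z_0,x)$ and on $(c_0,y)$. Clip $F_1$ and $F_2$ to $[-M,M]$. The sum of the clipped functions integrates to zero against $\pi-\tilde\pi$, and its sign is never opposite to that of $F_1+F_2$. It therefore vanishes almost surely.

Letting $M\to\infty$ gives $F_1=-F_2$. Thus $F_1$ is invariant under the flip and translations, and hence constant. Being odd, it is zero. So $U$ is even in $x$, and so is $m=z_0(\tau_0U-U)/2$.

### Proof of Proposition 1

Suppose $m$ is not constant. Choose a basis element $Q^\alpha\in\mathbb H$ of least degree $k$ such that $D_\alpha m\ne0$, and choose $\chi$ with $\langle D_\alpha m,\chi\rangle\ne0$. For $W=\chi\nabla Q^\alpha$, formula (13) gives $\langle\nabla m,W\rangle\ne0$.

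Write $m_j=gm$ when $g0=j$. By (1), $\partial_jm=\partial_0m_j$. Averaging over $G$ therefore gives
$$\langle\nabla m,W\rangle=\langle\nabla m,W'\rangle,\qquad W'_j=\int_{g0=j}(g\chi)\;g(\partial_{g^{-1}0}Q^\alpha)\,d\nu(g),$$
where $\|W'\|\le\|W\|$.

Let $R\in\mathbb H$ be primitive of degree at least $k$. Then $R(\partial)$ kills the second factor of the integrand, which has degree $k-1$. By Lemma 2, it sends the first factor to $o(1)$ uniformly in $g$. Hence $R(\partial)W'=0$ by (11).

On the other hand, $m$ is even, so each $D_\beta m$ has mean zero. It depends only on primitives in $\mathbb H$ of degree at least $k$. By (13), $\nabla m$ lies in the closed span of the fields $R\diamond V$, with $R$ as above and $V$ polynomial. All of these are orthogonal to $W'$, a contradiction.

So $m$ is constant, and hence so is $f=\theta^{-1}\tanh m$. ∎

## V. General Channel

We pass to other channels using the known fact that the BSC is the least capable BMS channel of a given capacity [16]. The argument is short.

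A BMS channel is a mixture of BSCs whose flip probability $\mathsf p$ is known to the receiver. For an input bit equal to one with probability $a$, the mutual information is $\mathbb E[h(a*\mathsf p)-h(\mathsf p)]$, where $a*p=a(1-p)+p(1-a)$. The function $v\mapsto h(a*h^{-1}(v))$ is convex [17]. So this information is at least that of any BSC of equal or smaller capacity. Replacing one channel use at a time with the chain rule, we see that $H(X|Y)$ is at most its value on such a BSC.

Fix $0<R<\mathsf C_1<\mathsf C<1$, and apply Theorem 1 to the BSC of capacity $\mathsf C_1$. Put $D=\max(d,n^{1-c})$. Except with probability $ne^{-cD}$, the maximum likelihood estimate is at distance less than $D$ from $X$. Fano's inequality, in its bit and block forms, gives a constant $c'>0$ such that
$$H(X|Y)\le n^{1-c'},\qquad\text{and}\qquad H(X|Y)\le e^{-c'd}\ \text{ if }d\ge n^{1-c}.$$
These bounds then hold on every BMS channel of capacity at least $\mathsf C_1$.

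On any channel, $P_B\le H(X|Y)$. For the bit error probability, take a channel of capacity at least $\mathsf C$ and erase each output with probability $a=1-\mathsf C_1/\mathsf C$. Call the result $Y'$. Integrating the derivative in the erasure probability gives
$$H(X|Y')\ge na\,I(X_0;Y_0|Y_{\sim0})\ge(2\log2)\,na\,\mathsf C\,P_b .$$
Both inequalities use the concavity of mutual information in the input law. We arrive at

**Theorem 2.** *Let $0<R<\mathsf C<1$. There are $c>0$ and $n_0$ with the following property. Take any doubly transitive binary linear code of length $n\ge n_0$, rate at most $R$ and minimum distance $d$. On every BMS channel of capacity at least $\mathsf C$,*
$$P_b\le n^{-c},\qquad\text{and}\qquad P_B\le e^{-cd}\ \text{ if }d\ge n^{1-c}.$$

A primitive narrow-sense BCH code of length $2^k-1$ and designed distance $2t+1$ has redundancy at most $kt$. Its extension by a parity bit is invariant under the affine group of $\mathbb F_{2^k}$, which is doubly transitive [18]. At rate at most $R$, we therefore have $d\ge2(1-R)n/\log_2(n+1)$, and Theorem 2 applies to the extended code.

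On the BSC($p$), replacing the output of the parity bit by a fair coin multiplies $P_B$ by at most $1/(2p)$. The comparison above then covers the unextended code on all BMS channels.

**Corollary 2.** *Binary primitive narrow-sense BCH codes achieve capacity on every BMS channel under block maximum likelihood decoding. For $0<R<\mathsf C<1$ there is $c>0$ such that every sufficiently long such code of rate at most $R$, extended or not, satisfies*
$$P_B\le\exp(-cn/\log n)$$
*on all BMS channels of capacity at least $\mathsf C$.*

**Example 1.** BCH codes of rate at most $1/2$ have $P_B=e^{-\Theta(d)}$ on the BSC($p$) for every $0<p\le0.11$. The lower bound $P_B\ge p^d$ comes from the event that the errors cover a fixed codeword of minimum weight.

## References

[1] C. Méasson, A. Montanari, T. Richardson and R. Urbanke, "Life above threshold: from list decoding to area theorem and MSE," *IEEE ITW*, 2004.

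[2] S. Kudekar, S. Kumar, M. Mondelli, H. D. Pfister, E. Şaşoğlu and R. Urbanke, "Reed–Muller codes achieve capacity on erasure channels," *IEEE Trans. Inf. Theory*, vol. 63, 2017.

[3] G. Reeves and H. D. Pfister, "Reed–Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity," arXiv:2110.14631.

[4] E. Abbe and C. Sandon, "A proof that Reed–Muller codes achieve Shannon capacity on symmetric channels," *FOCS*, 2023.

[5] H. D. Pfister and G. Reeves, "From symmetry to capacity: nested codes on binary memoryless symmetric channels," arXiv:2504.15394.

[6] J. Hązła, A. Samorodnitsky and O. Sberlo, "On codes decoding a constant fraction of errors on the BSC," *STOC*, 2021.

[7] S. Chatterjee, *Superconcentration and Related Topics*, Springer, 2014.

[8] J. Ding, R. Eldan and A. Zhai, "On multiple peaks and moderate deviations for the supremum of a Gaussian field," *Ann. Probab.*, vol. 43, 2015.

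[9] R. Eldan and R. Gross, "Concentration on the Boolean hypercube via pathwise stochastic analysis," *Invent. Math.*, vol. 230, 2022.

[10] J. Kahn, G. Kalai and N. Linial, "The influence of variables on Boolean functions," *FOCS*, 1988.

[11] S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

[12] D. M. Kane, "A structure theorem for poorly anticoncentrated Gaussian chaoses and applications to the study of polynomial threshold functions," arXiv:1204.0543.

[13] A. De and R. Servedio, "Efficient deterministic approximate counting for low-degree polynomial threshold functions," arXiv:1311.7178.

[14] R. Herry, D. Malicet and G. Poly, "Limit distributions for polynomials with independent and identically distributed entries," arXiv:2412.06749.

[15] M. Nutz, *Introduction to Entropic Optimal Transport*, lecture notes, Columbia University.

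[16] E. Şaşoğlu, *Polar Coding Theorems for Discrete Systems*, Ph.D. thesis, EPFL, 2011.

[17] A. D. Wyner and J. Ziv, "A theorem on the entropy of certain binary sequences and applications: Part I," *IEEE Trans. Inf. Theory*, vol. 19, 1973.

[18] F. J. MacWilliams and N. J. A. Sloane, *The Theory of Error-Correcting Codes*, North-Holland, 1977.
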